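\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand\bR{\mathbb{R}}
\newcommand\cK{\mathcal{K}}
\newcommand\cP{\mathcal{P}}
\newcommand\bn{\bar\nabla}

\begin{document}

\title[Degenerate curvature equations]
{Solving degenerate curvature equations with arbitrary boundary
values in the class $C^{1,1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirichlet problem for graphs of prescribed $k$th
mean curvature $\psi^{k}\geq0$, with $\psi\in C^{1,1}$ and arbitrary
$C^{3,1}$ boundary values, has a unique admissible solution with
second derivatives bounded up to the boundary. The domain is
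uniformly convex or uniformly $k$-convex, and a subsolution is
assumed to exist, which is automatic if $\psi\equiv0$. The proof
transfers the problem to a closed surface with three more dimensions.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a bounded smooth domain in $\bR^{n}$, $n\geq2$. For a
function $u$ on $G$ write $\kappa[u]\in\bR^{n}$ for the principal
curvatures of its graph, signed so that they are nonnegative for
convex $u$. Let $S_{k}$ be the $k$th elementary symmetric function,
$2\leq k\leq n$, and let functions $\psi\geq0$ and $\varphi$ be given.
The problem of prescribed $k$th mean curvature is
\begin{equation}\label{1.1}
S_{k}(\kappa[u])=\psi^{k}(x,u)\quad\text{in }G,\qquad
u=\varphi\quad\text{on }\partial G .
\end{equation}
One looks for solutions with $\kappa[u]$ in the closure of the cone
$\cK_{k}=\{S_{1}>0,\dots,S_{k}>0\}$. For $k=2$ one prescribes the
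scalar curvature, and for $k=n$ the Gauss curvature.

For $\psi>0$ smooth solutions were obtained by Caffarelli, Nirenberg,
and Spruck \cite{CNS5} when $\varphi$ is constant, and by Ivochkina
\cite{Iv} for general $\varphi$ (see also \cite{LT}). If $\psi$ may
vanish, the equation degenerates. Lipschitz viscosity solutions were
then constructed by Trudinger \cite{Tr}, and the best regularity to be
expected is $C^{1,1}$. Jiao and Wang \cite{JW} proved it for zero
boundary values in uniformly convex domains, and interior estimates
are given in \cite{JJ}. The case $k=n$, $\psi\equiv0$ is the homogeneous
Monge--Amp\`ere equation, treated in \cite{CNS86}. To the best of our
knowledge, for $2\leq k\leq n-1$ and general boundary values the
existence of a $C^{1,1}(\bar G)$ solution has remained open, even for
$\psi\equiv0$ in a ball. By contrast, for the Hessian equation, in which
the eigenvalues of $D^{2}u$ replace $\kappa[u]$, this is a classical
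theorem of Krylov \cite{K89,K95}, reproved in \cite{ITW}; see \cite{Ly}
for recent progress.

Here we solve this problem for $\psi\in C^{1,1}$ and
$\varphi\in C^{3,1}$, the regularity of the data in Krylov's theorem.
The result covers a class of curvature functions that also contains the
product of all sums of $q$ principal curvatures, studied with
zero boundary values in \cite{Do}. In one respect we assume more than
\cite{JW}, where $\psi^{k/(k-1)}\in C^{1,1}$ suffices. We do not know
whether it suffices for general $\varphi$.

Our tool is the reduction that Krylov applies to stochastic games in
\cite{K15}. If $\rho$ is a defining function of $G$, one regards
$v=(u-\varphi)/\rho$ as a function on
\[
\Gamma=\{(x,y)\in\bar G\times\bR^{4}:\ |y|^{2}=\rho(x)\}.
\]
This surface has no boundary, and $\partial G$ becomes its equator
$\{y=0\}$. In \cite{K15} a Lipschitz estimate for $v$ is carried across
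the equator by means of a weight that is very concave in $y$. We carry
an upper bound for the second derivatives of $v$ across it, and at
the equator this is a bound for the second normal derivative of $u$.
The surface goes back to Krylov's work on Bellman equations (see
\cite{K94b}, and \cite{HD} for an application). We also owe to him the
plan of combining a boundary estimate with a ``weak interior'' one
\cite{K94a,ITW}, and the use of rotations and time changes in
differentiating the equation.

The new difficulty is that the coefficients of \eqref{1.1} depend on
$Du$, so that two differentiations produce terms cubic in $D^{2}u$. Two
facts overcome it. On $\Gamma$, the gradient of $v$ enters $Du$ only
with a factor vanishing at the equator. Also, the positive term in
Bernstein's inequality for $v$ on $\Gamma$ dominates the weighted sum of
the squared curvatures. The second fact gives a barrier that vanishes on
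$\partial G$ and still absorbs that sum (Lemma \ref{L5.1}).

The results are stated in Section \ref{S2}. Section \ref{S3} collects
properties of the linearized operator, and Section \ref{S4} contains the
estimates on $\Gamma$. We finish the a priori estimate in Section
\ref{S5} and prove existence and uniqueness in Section \ref{S6}.

\section{Main results}\label{S2}

We consider the problem
\begin{equation}\label{2.1}
f(\kappa[u])=\psi(x,u)\quad\text{in }G,\qquad
u=\varphi\quad\text{on }\partial G .
\end{equation}

\begin{assumption}\label{A1}
The set $\cK\subset\bR^{n}$ is an open convex symmetric cone with vertex
at $0$. It contains the open positive orthant and does not contain
$(0,\dots,0,1)$. The function $f\in C^{\infty}(\cK)\cap C(\bar\cK)$ is
symmetric, concave, homogeneous of degree one, and zero on
$\partial\cK$, and $f_{i}:=\partial f/\partial\kappa_{i}>0$ in $\cK$.
With a constant $C_{0}$, for all $\kappa\in\cK$ and all $j$,

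(i) $f(1,\dots,1,t)\to\infty$ as $t\to\infty$;

(ii) $\sum_{i}f_{i}\leq C_{0}f_{j}$ if $\kappa_{j}<0$;

(iii) $f_{j}|\kappa_{j}|\leq C_{0}f+
C_{0}\big(f_{j}\sum_{i\ne j}f_{i}\kappa_{i}^{2}\big)^{1/2}$.
\end{assumption}

\begin{remark}
The assumption holds for $f=S_{k}^{1/k}$ on $\cK_{k}$, $2\leq k\leq n$.
Everything is standard except perhaps (iii), a form of an inequality of
Ivochkina. Let $s_{l}$ be the elementary symmetric functions of the
$\kappa_{i}$ with $i\ne j$. Then $\partial_{j}S_{k}=s_{k-1}$ and
$S_{k}=\kappa_{j}s_{k-1}+s_{k}$, and
\[
s_{k-1}\sum_{i\ne j}\kappa_{i}^{2}\partial_{i}S_{k}
=S_{k}\sum_{i\ne j}\kappa_{i}^{2}\partial_{i}s_{k-1}
+ks_{k}^{2}-(k+1)s_{k-1}s_{k+1}.
\]
The first term on the right is nonnegative in $\cK_{k}$. By Newton's
inequality the rest is at least $ks_{k}^{2}/n$. Since
$|\kappa_{j}|s_{k-1}\leq S_{k}+|s_{k}|$, we get (iii).

The assumption also holds for the geometric mean of the sums
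$\kappa_{I}=\sum_{i\in I}\kappa_{i}$, $|I|=q\leq n-1$, on the cone where
they are all positive. Here $f_{j}=cf\sum_{I\ni j}\kappa_{I}^{-1}$. A
negative $\kappa_{j}$ occurs in the smallest sum, which gives (ii). For
(iii) use $|\kappa_{j}|\leq\kappa_{I}+\sum_{i\in I\setminus j}|\kappa_{i}|$
and $cf\sum_{I\ni i,j}\kappa_{I}^{-1}\leq(f_{i}f_{j})^{1/2}$.
\end{remark}

\begin{assumption}\label{A2}
(i) The domain $G$ is bounded and of class $C^{\infty}$. The principal
curvatures $\kappa^{\partial}\in\bR^{n-1}$ of $\partial G$ are either
all positive everywhere, or satisfy $(\kappa^{\partial},0)\in\cK$
everywhere.

(ii) We have $\varphi\in C^{3,1}(\bar G)$. The function
$\psi(x,x_{n+1})$ is of class $C^{1,1}$ on bounded subsets of
$\bar G\times\bR$, nonnegative, and nondecreasing in $x_{n+1}$.
\end{assumption}

Both assumptions are in force throughout. A function
$u\in C^{2}(\bar G)$ is \emph{admissible} if $\kappa[u]\in\cK$ on
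$\bar G$.

\begin{theorem}\label{T1}
Let $\varphi$ and $\psi$ be smooth, and let $u\in C^{\infty}(\bar G)$ be
an admissible solution of \eqref{2.1} with $|u|+|Du|\leq M$. Then
$|D^{2}u|\leq C$ in $\bar G$, where $C$ depends only on $n$, $f$, $G$,
$M$, and upper bounds for $\|\varphi\|_{C^{4}(\bar G)}$ and
$\|\psi\|_{C^{2}(\bar G\times[-M,M])}$. In particular, $C$ does not
depend on $\inf\psi$.
\end{theorem}

\begin{theorem}\label{T2}
Suppose that there is an admissible $\underline u\in C^{2}(\bar G)$ with
$f(\kappa[\underline u])\geq\psi(x,\underline u)$ in $G$ and
$\underline u=\varphi$ on $\partial G$. Then there is exactly one
$u\in C^{1,1}(\bar G)$ that equals $\varphi$ on $\partial G$ and satisfies
$\kappa[u]\in\bar\cK$ and $f(\kappa[u])=\psi(x,u)$ almost everywhere
in $G$.
\end{theorem}

\begin{corollary}\label{C}
For every $\varphi\in C^{3,1}(\bar G)$ there is exactly one
$u\in C^{1,1}(\bar G)$ with $u=\varphi$ on $\partial G$ and
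$\kappa[u]\in\partial\cK$ almost everywhere.
\end{corollary}

For $\cK=\cK_{2}$ the corollary gives a $C^{1,1}$ graph of zero scalar
curvature with the given boundary. The examples in \cite{CNS86}, where
$k=n$, show that in general one can neither replace $C^{1,1}$ with $C^{2}$
nor replace $C^{3,1}$ with $C^{3,\alpha}$, $\alpha<1$.

\section{On the linearized operator}\label{S3}

In Sections \ref{S3}--\ref{S5} the function $u$ is as in Theorem
\ref{T1}, and $C$ stands for positive constants with the dependence
described there. A vector subscript means a Euclidean derivative:
$\chi_{\xi}=D\chi\cdot\xi$ and $\chi_{\xi\sigma}=D^{2}\chi(\xi,\sigma)$.

Call a quadratic form admissible, relative to a scalar product, if its
eigenvalues lie in $\cK$. Such forms make up an open convex cone that is
stable under adding nonnegative forms \cite{CNS3}. The diagonal of a form
in an orthonormal basis is a convex combination of permutations of its
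eigenvalues. So the diagonal of an admissible form lies in $\cK$, and $f$
is at least as large there as at the eigenvalues. In particular, the
restriction of an admissible form to a hyperplane has eigenvalues in
\[
\cK'=\{\lambda\in\bR^{n-1}:(\lambda,t)\in\cK\text{ for some }t\}.
\]
Since $(0,\dots,0,1)\notin\cK$, averaging over permutations shows that
the sum of the coordinates is positive on $\cK'$ and on $\cK$.

We use $x$ as coordinates on the graph and put
\[
p=Du,\quad W=(1+|p|^{2})^{1/2},\quad \pi=p/W^{2},\quad
g=I+p\otimes p,\quad h=D^{2}u/W .
\]
Let $\nabla$ be the connection of $g$ and $\nu$ the upward unit normal.
Parallel transport along a curve is given by
\begin{equation}\label{3.1}
\dot\sigma=-(\dot p\cdot\sigma)\,\pi .
\end{equation}
For a function $\chi$ on $\bR^{n+1}$ we have
$\nabla^{2}\chi=D^{2}\chi+\chi_{\nu}h$ on the graph.

At a point $x_{0}$ take a $g$-orthonormal eigenbasis $e_{j}$ of $h$ and set
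\[
\mu=\Big(\sum_{j}f_{j}\Big)^{-1},\qquad a_{j}=\mu f_{j},\qquad
\sigma_{j}=a_{j}^{1/2}e_{j},\qquad A=\sum_{j}a_{j}\kappa_{j}^{2}.
\]
For a covector $\omega$ let
$|\omega|_{a}^{2}=\sum_{j}(\omega\cdot\sigma_{j})^{2}$. Introduce
\[
L\chi=\sum_{j}\nabla^{2}\chi(\sigma_{j},\sigma_{j})
=\sum_{j}\chi_{\sigma_{j}\sigma_{j}}-\frac{\mu\psi}{W}\,p\cdot D\chi,
\qquad J\chi=L\chi+(A-\mu\psi_{\nu})\chi .
\]
These objects are used at one point at a time, so their regularity in
$x_{0}$ plays no role.

By concavity and homogeneity, $\mu f(\lambda)\leq\sum a_{j}\lambda_{j}$
on $\bar\cK$, with equality at $\lambda=\kappa(x_{0})$. Hence, for any
$x\in\bar G$ and any vectors $\tilde\sigma_{j}$,
\begin{equation}\label{3.2}
g_{x}(\tilde\sigma_{i},\tilde\sigma_{j})=a_{j}\delta_{ij}
\quad\Longrightarrow\quad
\sum_{j}h_{x}(\tilde\sigma_{j},\tilde\sigma_{j})\geq\mu\psi(x,u(x)),
\end{equation}
with equality for $x=x_{0}$, $\tilde\sigma_{j}=\sigma_{j}$. Here $a_{j}$
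and $\mu$ are frozen at $x_{0}$. Transporting $\sigma_{j}$ along a
geodesic with velocity $\xi$, we find at interior points that
\begin{equation}\label{3.3}
\sum_{j}\nabla_{\xi}h(\sigma_{j},\sigma_{j})=\mu\nabla_{\xi}\psi,\qquad
\sum_{j}\nabla^{2}_{\xi\xi}h(\sigma_{j},\sigma_{j})
\geq\mu\nabla^{2}\psi(\xi,\xi).
\end{equation}
Next, $\mu f(1,\dots,1,1+t)\leq1+t\min_{j}a_{j}$ for $t\geq0$. Thus
$\mu\leq1/f(1,\dots,1)$, and by Assumption \ref{A1}(i), for every
$\varepsilon>0$,
\begin{equation}\label{3.4}
\mu\leq\varepsilon+C_{\varepsilon}|\omega|_{a}^{2}
\qquad\text{if }|\omega|=1 .
\end{equation}

\begin{lemma}\label{L3.1}
There are $\delta_{0}\in(0,1)$ and $\rho\in C^{\infty}(\bar G)$, depending
only on the data, such that $\rho>0$ in $G$, $\rho=0$ on $\partial G$, and
the following holds on the set $\{\rho\leq\delta_{0}\}$. The distance $d$ to
$\partial G$ is smooth, $\rho$ is a function of $d$ with positive
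derivative, and $L\rho\leq-1$.
\end{lemma}

\begin{proof}
On $T_{x}\partial G$ the form $-D^{2}d$ is the second fundamental form of
$\partial G$. For any $p\in\bR^{n}$ its eigenvalues relative to
$I+p\otimes p$ lie in $\cK'$. This is clear if $\kappa^{\partial}>0$. In
the other case we are restricting the admissible second fundamental form
of $\partial G\times\bR$ to the hyperplane $\{(\xi,p\cdot\xi)\}$.

As $t\to\infty$, one eigenvalue of $-D^{2}d+t\,Dd\otimes Dd$ tends to
infinity and the others tend to those just described
\cite[Lemma 1.2]{CNS3}. By compactness there is $c_{1}>0$ such that
$-D^{2}d-2c_{1}g+C\,Dd\otimes Dd$ is admissible relative to $g$ whenever
$d\leq c_{1}$ and $|p|\leq M$. Evaluating this form on the $\sigma_{j}$ and
using \eqref{3.4}, we get $Ld\leq-c_{1}+C_{1}|Dd|_{a}^{2}$. Take
$\rho=2(d-C_{1}d^{2})/c_{1}$ for small $d$ and extend it as a positive
function.
\end{proof}

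Put $s_{j}=\rho_{\sigma_{j}}$, so that $|s|=|D\rho|_{a}$. For
$\delta\leq\delta_{0}$ put $w_{\delta}=3-\rho/\delta$. Then
\begin{equation}\label{3.5}
L(\rho w_{\delta})\leq-1-2|s|^{2}/\delta
\qquad\text{on }\{\rho\leq\delta\}.
\end{equation}

\begin{lemma}\label{L3.2}
We have $J(1/W)\leq0$. Moreover, there is a smooth function $\Theta_{0}$
with $1/C\leq\Theta_{0}\leq C$, $J\Theta_{0}\leq-(1+A)$, and
$|D\Theta_{0}|_{a}^{2}\leq C(1+A)$ in $G$.
\end{lemma}

\begin{proof}
The Weingarten and Codazzi equations and \eqref{3.3} give
$L\nu=-\mu\nabla\psi-A\nu$, where $\nabla\psi=D\psi-\psi_{\nu}\nu$. The
last component of this identity reads $J(1/W)=-\mu D_{n+1}\psi\leq0$.

Let $\ell=|x-x^{*}|^{2}$ with $x^{*}\notin\bar G$. By \eqref{3.4},
$L\ell\geq1/C-C|D\ell|_{a}^{2}$. Therefore $Je^{m\ell}\geq1+A$ for a large
constant $m$. Take $\Theta_{0}=C/W-e^{m\ell}$ with $C$ large.
\end{proof}

On $\{\rho\leq\delta_{0}\}$ let
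$A'=\sum_{j,\alpha}h(\sigma_{j},\tau_{\alpha})^{2}$, where the
$\tau_{\alpha}$ form a $g$-orthonormal basis of $\ker D\rho$. If $e_{l}$ is
the eigenvector closest to the normal line of this hyperplane, then
$2A'\geq\sum_{j\ne l}a_{j}\kappa_{j}^{2}$. By Assumption \ref{A1}(iii),
$a_{j}|\kappa_{j}|\leq C\mu+C(a_{j}A')^{1/2}$ for all $j$. Consequently,
for any vector $\xi$ and covector $\omega$,
\begin{equation}\label{3.6}
\Big|\sum_{j}u_{\xi\sigma_{j}}\,\omega\cdot\sigma_{j}\Big|
\leq C|\xi|\big(\mu|\omega|+\sqrt{A'}\,|\omega|_{a}\big).
\end{equation}
The proof of the next lemma follows Ivochkina \cite{Iv}.

\begin{lemma}\label{L3.3}
On $\{\rho\leq\delta_{0}\}$ we have $|(u-\varphi)_{\xi}|\leq C\rho|\xi|$ for
all $\xi\in\ker D\rho$.
\end{lemma}

\begin{proof}
Let $L'\chi=L\chi-2\sum_{j}u_{\pi\sigma_{j}}\chi_{\sigma_{j}}$. Multiply
\eqref{3.2} by $W$ and differentiate along a line, using \eqref{3.1}. This
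gives $|L'D_{i}u|\leq C$. Let $\chi^{\alpha}$ run through the functions
$(D_{i}\rho\,D_{l}-D_{l}\rho\,D_{i})(u-\varphi)$, and let
$X^{2}=\sum_{\alpha}|D\chi^{\alpha}|_{a}^{2}$. Then $A'\leq C(1+X^{2})$, and
$|L'\chi^{\alpha}|\leq C(1+X)$ by \eqref{3.6}. For
$\Phi=\pm\chi^{\alpha_{0}}+\sum_{\alpha}(\chi^{\alpha})^{2}$, one more use of
\eqref{3.6} gives
\[
L\Phi\geq2X^{2}-C(1+X)(1+|D\Phi|_{a})-C\mu|D\Phi|
\geq-C-C_{2}|D\Phi|_{a}^{2}-C\mu|D\Phi| .
\]
So $\tilde\Phi=e^{C_{2}\Phi}-1$ is bounded, vanishes on $\partial G$, and
satisfies $L\tilde\Phi+C_{3}\mu|D\tilde\Phi|\geq-C$. By \eqref{3.4} and
\eqref{3.5} we can fix $\delta$ such that
$L(\rho w_{\delta})+C_{3}\mu|D(\rho w_{\delta})|\leq-1/2$ on
$\{\rho\leq\delta\}$. For a large constant $m$, the function
$\tilde\Phi-m\rho w_{\delta}$ is nonpositive on the boundary of this set and
has no interior maximum. Hence $|\chi^{\alpha_{0}}|\leq C\rho$.
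\end{proof}

\section{An auxiliary inequality on a closed surface}\label{S4}

Let $\theta(x)$ be the point of $\partial G$ nearest to $x$. For
$\delta\leq\delta_{0}$ the coordinates $z=(\theta,y)$ identify
$\Gamma_{\delta}=\Gamma\cap\{\rho\leq\delta\}$ with
$\partial G\times\{y\in\bR^{4}:|y|^{2}\leq\delta\}$. The point $x$ depends
smoothly on $z$, so smooth functions of $x$ are smooth on
$\Gamma_{\delta}$. The boundary of $\Gamma_{\delta}$ is $\{\rho=\delta\}$; the
points over $\partial G$ are interior.

We give $\Gamma_{\delta_{0}}$ the product metric
$\gamma^{2}|d\theta|^{2}+|dy|^{2}$, with scalar product
$\langle\cdot,\cdot\rangle$ and connection $\bn$. The constant $\gamma>0$ is
fixed so that $\gamma|\theta_{\sigma}|\leq|\sigma|/50$ for all
$\sigma\in\bR^{n}$. Observe that $\sum_{j}|\sigma_{j}|^{2}\leq1$.

Let $\mathbf e_{1},\dots,\mathbf e_{4}$ be the standard basis of $\bR^{4}$.
For $\sigma\in\bR^{n}$ define the vector fields
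\begin{gather*}
V^{i}(\sigma)=(y^{i}\theta_{\sigma},\tfrac12\rho_{\sigma}\mathbf e_{i}),
\qquad
Y(\sigma)=\sum_{i}y^{i}V^{i}(\sigma)
=(\rho\theta_{\sigma},\tfrac12\rho_{\sigma}y),\\
Z(\sigma)=(2\rho_{\sigma}\theta_{\sigma}+\rho\theta_{\sigma\sigma},
\tfrac12\rho_{\sigma\sigma}y),
\end{gather*}
where $\theta_{\sigma\sigma}$ is the covariant acceleration of the curve
$\theta(x+t\sigma)$ in $\partial G$. A function $\chi=\chi(\theta,\rho)$
satisfies $y\cdot D_{y}\chi=2\rho\,\partial_{\rho}\chi$ and
$\Delta_{y}\chi=4\rho\,\partial_{\rho}^{2}\chi+8\partial_{\rho}\chi$. The
chain rule therefore gives
\begin{align}
(\rho\chi)_{\sigma}&=d\chi(Y(\sigma))+\rho_{\sigma}\chi,\label{4.1}\\
(\rho\chi)_{\sigma\sigma}&=\sum_{i}\bn^{2}\chi(V^{i}(\sigma),V^{i}(\sigma))
+d\chi(Z(\sigma))+\rho_{\sigma\sigma}\chi .\label{4.2}
\end{align}
The second formula is where $y$ has to have four components. Set
\begin{equation}\label{4.3}
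V^{i}_{j}=V^{i}(\sigma_{j}),\qquad V_{0}=\sum_{j}Z(\sigma_{j})+Y(b),\qquad
c=-\sum_{j}\rho_{\sigma_{j}\sigma_{j}}-\rho_{b},
\end{equation}
where $b=-\mu\psi p/W$. Then $c=-L\rho\geq1$, the $y$-component of $V_{0}$
is $-cy/2$, and
\[
\bar L\chi:=L(\rho\chi)=\sum\bn^{2}\chi(V,V)+d\chi(V_{0})-c\chi .
\]
Here and below, in sums without indices $V$ runs through the $V^{i}_{j}$.
For an indexed family, $|\cdot|$ is the root of the sum of the squared norms.

Introduce the smooth function $v=(u-\varphi)/\rho$ and put
\[
N=|\bn v|,\qquad T=\bn^{2}v,\qquad E=\sum|T(V,\cdot)|^{2}.
\]
The bound for $Du$ and Lemma \ref{L3.3} imply that
\begin{equation}\label{4.4}
|v|+|D_{\theta}v|+|y|\,|D_{y}v|\leq C,\qquad \rho N^{2}\leq C .
\end{equation}

We now explain how the equation is differentiated on $\Gamma$. Take an
interior point $z_{0}$ and a geodesic $z(t)$ through it with unit velocity
$\zeta=(\zeta',\eta)$. Let $x(t)$ be its projection and $p(t)=Du(x(t))$.
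Dots denote covariant derivatives at $t=0$. Freeze $\mu$ at $x(0)$, let
$\psi(t)=\psi(x(t),u(x(t)))$, and put $b(t)=-\mu\psi(t)p(0)/W(0)$. Given
smooth extensions $\sigma_{j}(t)$ of the $\sigma_{j}$, put
$s_{j}(t)=\rho_{\sigma_{j}(t)}$ and define $V(t)$, $V_{0}(t)$, $c(t)$ by
\eqref{4.3}. By \eqref{4.1} and \eqref{4.2},
\begin{equation}\label{4.5}
\begin{split}
I(t)&:=\sum_{j}u_{\sigma_{j}(t)\sigma_{j}(t)}
-\mu\psi(t)\frac{1+p(0)\cdot p(t)}{W(0)}\\
&\phantom{:}=\sum T(V,V)+dv(V_{0})-cv+\phi ,
\end{split}
\end{equation}
where $\phi=\sum_{j}\varphi_{\sigma_{j}\sigma_{j}}+\varphi_{b}-\mu\psi/W(0)$.

Let $\Pi(t)$ be the transport \eqref{3.1} along $x(t)$, and let $P$ be
skew-symmetric relative to $g_{x(0)}$. The fraction in \eqref{4.5} is at most
$W(t)$. Hence by \eqref{3.2}
\begin{equation}\label{4.6}
\sigma_{j}(t)=\Pi(t)e^{tP}\sigma_{j}\quad\Longrightarrow\quad
I(t)\geq0=I(0).
\end{equation}
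This holds for small $t$ of both signs, also when $z_{0}$ is on the equator.

Three facts will be used repeatedly. First, the definitions of $V$, $V_{0}$,
and $\gamma$, together with $c>0$, give
\begin{equation}\label{4.7}
\begin{split}
|\dot V|&\leq\tfrac1{50}+C|\dot s|+C|y|(1+|\dot\sigma|),\\
\langle\zeta,\dot V_{0}\rangle&\leq C|\dot s|+C(|y|+|s|)(1+|\dot\sigma|).
\end{split}
\end{equation}
Second, for any linear form $\ell$ on $\bR^{n}$ there is a skew-symmetric $P$
with
\begin{equation}\label{4.8}
|P|\leq C|\ell|,\qquad
|\ell(\sigma)+\rho_{P\sigma}|\leq C|\ell|\,|\rho_{\sigma}|
\quad\text{for all }\sigma .
\end{equation}
Indeed, let $e$ be a $g$-unit normal to $\ker D\rho$ and take
$P\sigma=g(m,\sigma)e-g(e,\sigma)m$, with $m\in\ker D\rho$ chosen so that
$\ell(\sigma)+\rho_{P\sigma}$ vanishes on $\ker D\rho$.

Third, by \eqref{4.1}, for a fixed vector $\sigma$,
\begin{equation}\label{4.9}
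p\cdot\sigma=\varphi_{\sigma}+dv(Y(\sigma))+\rho_{\sigma}v .
\end{equation}
Differentiating and using \eqref{4.4}, we obtain
\begin{equation}\label{4.10}
\dot p\cdot\sigma=T(\zeta,Y(\sigma))
+\big(dv(\zeta)+\tfrac12\eta\cdot D_{y}v\big)\rho_{\sigma}+\ell_{0}(\sigma),
\end{equation}
where $\ell_{0}$ is a linear form with $|\ell_{0}|\leq C$. We have
$\sum_{j}T(\zeta,Y(\sigma_{j}))^{2}\leq\rho E$, and the vectors $\dot x$
corresponding to $\eta=0$ span $\ker D\rho$. Therefore
\begin{equation}\label{4.11}
|\dot p|_{a}\leq C\big(1+N|s|+\sqrt{\rho E}\big),\qquad
A'\leq C(1+\rho E).
\end{equation}

\begin{theorem}\label{T4.1}
We have $N\leq C$ and $A\leq C(1+E)$ on $\Gamma_{\delta_{0}}$. There is
$\delta_{1}>0$, depending only on the data, such that
$\bar LN^{2}\geq E/2-C$ on $\Gamma_{\delta_{1}}$.
\end{theorem}

\begin{proof}
At a point where $N>0$ take $\zeta=\bn v/N$ and
$\sigma_{j}(t)=e^{tP}\sigma_{j}$, with $P$ given by \eqref{4.8} for
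$\ell(\sigma)=\rho_{\dot x\sigma}$. Then $|\dot\sigma|\leq C$ and
$|\dot s|\leq C|s|$. Inserting the factor $\Pi(t)$ would make $\dot I$
vanish, by \eqref{4.6}. Hence by \eqref{3.1}
\[
\dot I=2R,\qquad R:=\sum_{j}u_{\pi\sigma_{j}}\,\dot p\cdot\sigma_{j}.
\]
On the other hand, \eqref{4.5} gives
\[
\dot I=\sum\big[\bn_{\zeta}T(V,V)+2T(V,\dot V)\big]+T(\zeta,V_{0})
+N\langle\zeta,\dot V_{0}\rangle-cN+O(1).
\]
The curvature tensor of the product metric involves only
$\theta$-components, and those of $V$ are $O(|y|)$. So
\[
\tfrac12\bar LN^{2}=E+N\Big[\sum\bn_{\zeta}T(V,V)+T(\zeta,V_{0})\Big]
-\tfrac12cN^{2}+O(\rho N^{2}).
\]
Combining these relations we get
\[
\bar LN^{2}\geq E+\big(c-4|\dot V|^{2}-2\langle\zeta,\dot V_{0}\rangle
-C\rho\big)N^{2}-CN+4NR .
\]
By \eqref{4.7}, for sufficiently small $\rho$,
\begin{equation}\label{4.12}
\bar LN^{2}\geq E+\tfrac12N^{2}-C|s|^{2}N^{2}-C+4NR .
\end{equation}

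Suppose that the maximum of $N^{2}/w_{\delta}$ over $\Gamma_{\delta}$ is
attained at an interior point with $N\geq1$. At that point, by \eqref{3.5},
\begin{equation}\label{4.13}
\bar LN^{2}\leq-\tfrac13\big(1+2|s|^{2}/\delta\big)N^{2}.
\end{equation}
Also $2NT(\zeta,Y(\sigma))=-N^{2}\rho\rho_{\sigma}/(\delta w_{\delta})$ there.
So \eqref{4.10} yields $|\dot p|\leq CN$ and $|\dot p|_{a}\leq C(1+N|s|)$. Now
\eqref{3.6}, \eqref{4.11}, \eqref{4.4}, and then \eqref{3.4} show that
\[
4N|R|\leq C\mu N^{2}+C(N+\sqrt E)(1+N|s|)
\leq E+\tfrac12N^{2}+C|s|^{2}N^{2}+C .
\]
The constants do not depend on $\delta$. For a small fixed $\delta$,
\eqref{4.12} and \eqref{4.13} give $N\leq C$ at the maximum point. Where
$\rho\geq\delta$ we use \eqref{4.4}. Thus $N\leq C$ everywhere.

Polarization of \eqref{4.2} now gives
\begin{equation}\label{4.14}
\Big|u_{\sigma\xi}-\sum_{i}T(V^{i}(\sigma),V^{i}(\xi))\Big|
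\leq C|\sigma|\,|\xi| ,
\end{equation}
so that $A\leq C(1+E)$. It follows that
$|R|\leq C\sqrt A\,|\dot p|_{a}\leq C(1+\sqrt E)(1+\sqrt{\rho E})$. With
\eqref{4.12} this proves the last assertion where $N>0$. Where $N=0$ we have
$\bar LN^{2}=2E$.
\end{proof}

The function $N^{2}=\gamma^{-2}|D_{\theta}v|^{2}+4\rho(\partial_{\rho}v)^{2}$
is a smooth function of $x$. For $\delta\leq\delta_{1}$ set
\[
w=w_{\delta}-\varepsilon_{1}N^{2},\qquad
H=\tfrac12+2|s|^{2}/\delta+\tfrac12\varepsilon_{1}E .
\]

\begin{corollary}\label{C4.2}
One can fix $\varepsilon_{1}>0$, independent of $\delta$, so that on
$\Gamma_{\delta}$
\[
1\leq w\leq3,\qquad \bar Lw\leq-H,\qquad \sum dw(V)^{2}\leq H .
\]
Moreover, with $C$ independent of $\delta$,
\begin{equation}\label{4.15}
1+A+E\leq CH,\qquad |y|+|s|+\sqrt{\rho E}\leq C\sqrt{\delta H}.
\end{equation}
\end{corollary}

This follows from \eqref{3.5}, Theorem \ref{T4.1}, and the inequality
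$\sum dw(V)^{2}\leq2\rho|s|^{2}/\delta^{2}+8\varepsilon_{1}^{2}N^{2}E$.

The central step is to bound the second derivatives on $\partial G$ by those
inside $G$.

\begin{theorem}\label{T4.3}
There is $\delta>0$, depending only on the data, such that on $\partial G$
\[
u_{\xi\xi}\leq C|\xi|^{2}+C(1+M_{\delta})\rho_{\xi}^{2}
\quad\text{for all }\xi,\qquad
M_{\delta}:=\max_{\rho=\delta}|D^{2}u| .
\]
\end{theorem}

\begin{proof}
Let $Q$ be the maximum of $T(\zeta,\zeta)/w$ over the unit tangent vectors of
$\Gamma_{\delta}$. We show that $Q\leq C(1+M_{\delta})$ for a suitable
$\delta$. The theorem then follows from \eqref{4.14}, because
$\sum_{i}|V^{i}(\xi)|^{2}=\rho_{\xi}^{2}$ on the equator. Once $\delta$ is fixed,
the bound is clear if the maximum is attained at $\rho=\delta$. So let it be
attained at an interior point $z_{0}$ and a vector $\zeta$, and let $Q\geq1$.
Until $\delta$ is chosen, constants do not depend on it.

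The form $T-Qw\langle\cdot,\cdot\rangle$ is nonpositive and vanishes at
$(z_{0},\zeta)$. Hence at $z_{0}$, for every vector $U$,
\begin{equation}\label{4.16}
T(\zeta,U)=Qw\langle\zeta,U\rangle,\qquad
\bn_{U}T(\zeta,\zeta)=Q\,dw(U).
\end{equation}
Evaluate this form on the parallel transport of $\zeta+tU$ along the geodesic
with velocity $V$, and differentiate twice. This gives
\begin{multline}\label{4.17}
\bn^{2}_{VV}T(\zeta,\zeta)+4\bn_{V}T(\zeta,U)+2T(U,U)\\
\leq Q\big[\bn^{2}w(V,V)+4dw(V)\langle\zeta,U\rangle+2w|U|^{2}\big].
\end{multline}

\emph{Step 1. The variation.} Take $\sigma_{j}(t)$ as in \eqref{4.6}, with $P$
given by \eqref{4.8} for
$\ell(\sigma)=\rho_{\dot x\sigma}-\rho_{\pi}\ell_{0}(\sigma)$. We have
\[
\dot\sigma_{j}=P\sigma_{j}-(\dot p\cdot\sigma_{j})\pi,\qquad
\dot s_{j}=\rho_{\dot x\sigma_{j}}+\rho_{P\sigma_{j}}
-\rho_{\pi}\,\dot p\cdot\sigma_{j}.
\]
By \eqref{4.10}, \eqref{4.11}, \eqref{4.15}, and the bound $N\leq C$,
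\[
|\dot s|\leq C\sqrt{\delta H},\qquad
|\dot p|_{a}+|\dot\sigma|\leq C(1+\sqrt{\delta H}).
\]
Since $|y|+|s|\leq C$, inequalities \eqref{4.7} become
\begin{equation}\label{4.18}
|\dot V|\leq\tfrac1{50}+C\sqrt{\delta H},\qquad
\langle\zeta,\dot V_{0}\rangle\leq C\sqrt{\delta H}.
\end{equation}

\emph{Step 2. Second derivatives of the coefficients.} Put
$Q_{1}=1+\sqrt\delta\,Q$. Since $|Y(\sigma)|\leq C|y|\,|\sigma|$, formulas
\eqref{4.10} and \eqref{4.16} give $|\dot p|\leq CQ_{1}$. Differentiate
\eqref{4.9} twice with $\sigma$ fixed, and use \eqref{4.16}:
\[
\ddot p\cdot\sigma=Q\big[dw(Y(\sigma))+2w\langle\zeta,\dot Y(\sigma)\rangle
+w\rho_{\sigma}\big]+O(|\sigma|).
\]
Here $|\dot Y(\sigma)|\leq C(|y|\,|\sigma|+|\rho_{\sigma}|)$ and
$\sum_{j}dw(Y(\sigma_{j}))^{2}\leq\rho H$. Thus
$|\ddot p|_{a}\leq CQ_{1}\sqrt H$. Next, by \eqref{3.1},
\[
\ddot\sigma_{j}=P^{2}\sigma_{j}-2(\dot p\cdot P\sigma_{j})\pi
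-(\ddot p\cdot\sigma_{j})\pi
+(\dot p\cdot\sigma_{j})\big((\dot p\cdot\pi)\pi-\dot\pi\big),
\]
so that
\[
|\ddot\sigma|\leq C(1+|\dot p|)(1+|\dot p|_{a})+C|\ddot p|_{a}
\leq CQ_{1}\sqrt H .
\]
Also $|\ddot\psi|\leq C(1+\rho Q)$, because $u=\varphi+\rho v$. The fields $V$
are linear in the $\sigma_{j}$, while $V_{0}$, $c$, and $\phi$ are quadratic
in them. Hence
\begin{equation}\label{4.19}
|\ddot V|\leq CQ_{1}\sqrt H,\qquad
|\ddot V_{0}|+|\dot c|+|\ddot c|+|\ddot\phi|\leq CQ_{1}H .
\end{equation}

\emph{Step 3. The maximum principle.} By \eqref{4.6} and \eqref{4.5},
\begin{multline*}
0\leq\ddot I=\sum\big[\bn^{2}_{\zeta\zeta}T(V,V)+4\bn_{\zeta}T(V,\dot V)
+2T(\dot V,\dot V)\big]\\
+\bn_{\zeta}T(\zeta,V_{0})+2T(\zeta,\dot V_{0})-cT(\zeta,\zeta)\\
+2\sum T(V,\ddot V)+dv(\ddot V_{0})-2\dot c\dot v-\ddot cv+\ddot\phi .
\end{multline*}
The last line is at most $CQ_{1}H$, by \eqref{4.19} and $E\leq CH$.

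In the first two lines we commute derivatives so as to apply \eqref{4.17}, with
$U=\dot V$, and \eqref{4.16}. For third derivatives of $v$ the error is
$O(1+|\dot V|)$. For fourth derivatives it consists of bounded terms and of
terms in which the curvature tensor takes three of the vectors
$\zeta,\zeta,V,V$ and $T$ pairs the result with the fourth. If the fourth
vector is $V$, such a term is $O(\sqrt E)$. If it is $\zeta$, the term is
$O(\rho Q)$ by \eqref{4.16}. All these errors are $O(Q_{1}H)$. We arrive at
\[
0\leq Q\big[\bar Lw+4\sqrt H\,|\dot V|+2w|\dot V|^{2}
+2w\langle\zeta,\dot V_{0}\rangle\big]+CQ_{1}H .
\]
As $H\geq1/2$, \eqref{4.18} gives $|\dot V|\leq\sqrt H/20$ for small $\delta$.
Using $\bar Lw\leq-H$ and $w\leq3$, we conclude that
\[
0\leq\big(-\tfrac34Q+C\sqrt\delta\,Q+C\big)H .
\]
Fixing $\delta$ small, we get $Q\leq C$.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S5}

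It remains to bound $M_{\delta}$. The weight $w$ from the surface supplies the
barrier needed for this.

\begin{lemma}\label{L5.1}
There is $\Theta\in C(\bar G)$ with $\rho/C\leq\Theta\leq C\rho$ that has the
following property. Near any $x_{0}\in G$ there is a smooth
$\tilde\Theta\geq\Theta$ such that at $x_{0}$
\[
\tilde\Theta=\Theta,\qquad \Lambda:=-J\tilde\Theta\geq1+A,\qquad
|D\tilde\Theta|_{a}\leq C\big(|s|+\sqrt{\rho\Lambda}\big).
\]
\end{lemma}

\begin{proof}
Apply Corollary \ref{C4.2} with a small $\delta'$ in place of $\delta$. On
$\{\rho\leq\delta'\}$ we have
\[
J(\rho w)\leq-H+C\delta'H\leq-H/2 ,
\]
and $|D(\rho w)|_{a}\leq3|s|+\sqrt{\rho H}$ by \eqref{4.1}. Take $\Theta_{0}$
from Lemma \ref{L3.2}. Choose a constant $m$ so large that $mH/2\geq1+A$, and
that $m\rho w>\Theta_{0}$ where $\rho=\delta'$. Let
$\Theta=\min(m\rho w,\Theta_{0})$ for $\rho\leq\delta'$ and $\Theta=\Theta_{0}$
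elsewhere. For $\tilde\Theta$ take whichever of the two functions equals
$\Theta$ at $x_{0}$. If this is $\Theta_{0}$, then $\rho(x_{0})\geq1/C$, and
the gradient bound follows from Lemma \ref{L3.2}.
\end{proof}

For $K\geq1$ and $\beta,\tau\in(0,1/2)$ set $r=\rho+\tau$ and
\[
B(\xi,\xi)=r^{-\beta}\rho_{\xi}^{2}+K(\Theta+\tau)^{1-\beta}g(\xi,\xi),\qquad
Q=\max_{x\in\bar G,\ \xi\ne0}\frac{h(\xi,\xi)}{B(\xi,\xi)} .
\]

\begin{lemma}\label{L5.2}
There are $K$, $\beta$, and $\tau_{0}$, depending only on the data, such that
if $\tau\leq\tau_{0}$ and the maximum is attained inside $G$, then
$Q\leq C/\tau$.
\end{lemma}

\begin{proof}
Let the maximum be attained at $x_{0}\in G$ and a $g$-unit vector $\xi$. We may
assume that $Q\geq1/\tau$. We may also replace $\Theta$ with $\tilde\Theta$ near
$x_{0}$. Until they are chosen, constants do not depend on $K$ and $\beta$, and
they never depend on $\tau$. Put
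\[
\lambda=\beta\rho_{\xi}/r,\qquad q_{j}=\rho_{\xi}s_{j}/r .
\]
For a symmetric tensor $F$ define at $x_{0}$
\begin{multline*}
\cP F=\sum_{j}\big[\nabla^{2}_{\sigma_{j}\sigma_{j}}F(\xi,\xi)
+4\lambda\nabla_{\sigma_{j}}F(\xi,\sigma_{j})
+2\lambda^{2}F(\sigma_{j},\sigma_{j})\big]\\
+(A-\mu\psi_{\nu})F(\xi,\xi).
\end{multline*}
The $j$th bracket is the second derivative, along the geodesic with velocity
$\sigma_{j}$, of $F$ evaluated on the parallel transport of
$\xi+t\lambda\sigma_{j}$. Therefore $\cP h\leq Q\,\cP B$.

The Gauss and Codazzi equations give the Simons identity
\[
\nabla^{2}_{\sigma\sigma}h(\xi,\xi)=\nabla^{2}_{\xi\xi}h(\sigma,\sigma)
+h(\sigma,\sigma)|h\xi|_{g}^{2}-h(\xi,\xi)|h\sigma|_{g}^{2}.
\]
Combine it with \eqref{3.3}, the Codazzi equation, and
$\sum_{j}h(\sigma_{j},\sigma_{j})=\mu\psi\geq0$. The terms with $h(\xi,\xi)$
cancel, and we get
\begin{equation}\label{5.1}
Q\,\cP B\geq\cP h\geq-C(1+|\lambda|)\geq-C/\tau .
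\end{equation}

Maximality in $\xi$ means that $h(\xi,\sigma_{j})=QB(\xi,\sigma_{j})$, that is,
\[
r^{1-\beta}q_{j}=Q^{-1}h(\xi,\sigma_{j})
-K(\Theta+\tau)^{1-\beta}g(\xi,\sigma_{j}).
\]
Since $Qr^{1-\beta}\geq1$, this implies
\begin{equation}\label{5.2}
|q|\leq\sqrt A+CK\leq CK\sqrt\Lambda .
\end{equation}

Now we estimate $\cP B$. Let $o_{j}=\nabla^{2}\rho(\sigma_{j},\xi)$. From
$\nabla^{2}\rho=D^{2}\rho+\rho_{\nu}h$, the Codazzi equation, and \eqref{3.3} we
get
\[
|o|^{2}+\Big|\sum_{j}(\nabla_{\sigma_{j}}\nabla^{2}\rho)(\sigma_{j},\xi)\Big|
\leq C(1+A)\leq C\Lambda .
\]
Along the $j$th geodesic the first derivative of
$d\rho(\xi+t\lambda\sigma_{j})$ is $o_{j}+\beta q_{j}$. The sum of the second
derivatives is $2\lambda L\rho+O(\Lambda)$. Hence
\begin{align*}
r^{\beta}\cP(r^{-\beta}d\rho\otimes d\rho)
&=3\beta\frac{\rho_{\xi}^{2}}{r}L\rho+\beta(1+\beta)|q|^{2}
-4\beta q\cdot(o+\beta q)\\
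&\qquad+2|o+\beta q|^{2}+O(\Lambda)\\
&\leq-3\beta\rho_{\xi}^{2}/r+\beta|q|^{2}+C\Lambda .
\end{align*}
In the last step we used that either $L\rho\leq-1$ or $r\geq\delta_{0}$.

For $\Xi=(\Theta+\tau)^{1-\beta}$, concavity of the power gives
\[
J\Xi\leq(\Theta+\tau)^{-\beta}\big[-(1-\beta)\Lambda
+(\beta\Theta+\tau)(A+C)\big]\leq-c_{0}r^{-\beta}\Lambda
\]
with a constant $c_{0}>0$, if $\beta$ and $\tau$ are small. By Lemma \ref{L5.1},
\begin{align*}
r^{\beta}\cP(\Xi g)&=r^{\beta}\Big[J\Xi
+4\lambda\sum_{j}\Xi_{\sigma_{j}}g(\xi,\sigma_{j})+2\lambda^{2}\Xi\Big]\\
&\leq-c_{0}\Lambda+C\beta|q|+C\beta|\rho_{\xi}|\sqrt{\Lambda/r}
+C\beta^{2}\rho_{\xi}^{2}/r .
\end{align*}
Multiply this by $K$, add the previous estimate, and use \eqref{5.2} and
Young's inequality:
\[
r^{\beta}\cP B\leq(C-c_{0}K+CK^{2}\beta)\Lambda
-\beta(2-CK\beta)\rho_{\xi}^{2}/r .
\]
Choose first $K$ large and then $\beta$ small, so that the right-hand side is at
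most $-1$. Then \eqref{5.1} yields $Q\leq C/\tau$.
\end{proof}

We can now finish the proof of Theorem \ref{T1}. If the maximum defining $Q$ is
attained on $\partial G$, then Theorem \ref{T4.3} gives
$Q\leq C\tau^{\beta-1}+C\tau^{\beta}(1+M_{\delta})$. Thus in all cases
\[
Q\leq C/\tau+C\tau^{\beta}M_{\delta}.
\]
Where $\rho=\delta$ we have $B\leq Cg$, with $C$ independent of $\tau$. Since
$h$ has positive trace, it follows that $M_{\delta}\leq CQ$. Fixing $\tau$
sufficiently small, we obtain $Q\leq C$. Then $h\leq QB\leq Cg$ in $\bar G$, and
positivity of the trace gives $|D^{2}u|\leq C$. \qed

\section{Proof of Theorem \ref{T2} and Corollary \ref{C}}\label{S6}

\begin{proof}[Proof of Theorem \ref{T2}]
First suppose that $\varphi$, $\psi$, and $\underline u$ are smooth, that
$\psi>0$, and that $f(\kappa[\underline u])>\psi(x,\underline u)$.

\emph{The $C^{1}$ estimate.} Let $u$ be a smooth admissible solution. The
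function $u-\underline u$ has no negative interior minimum. The function $u$ has
no interior maximum, because the mean curvature of its graph is positive. So
$\underline u\leq u\leq\max\varphi$, and the inner normal derivative $v_{0}$ of
$u-\varphi$ is bounded below. On $T_{x}\partial G$ we have
$D^{2}u=D^{2}\varphi+v_{0}D^{2}d$, and $g$ is determined by $\varphi$. Both
$D^{2}u$ and $-D^{2}d$ have eigenvalues in $\cK'$ there, and hence positive
traces. This bounds $v_{0}$ above.

Suppose that $\log W+mu$, $m>0$, has an interior maximum with $W\geq2$. The
first-order condition says that $\nabla u$ is a principal direction with
curvature $-m/W$. By Assumption \ref{A1}(ii),
$|Du|_{a}^{2}\geq(1-W^{-2})/C_{0}$. The inequalities $J(1/W)\leq0$ and
$Lu=\mu\psi/W\geq0$ do not rely on a gradient bound, and they give
\[
0\geq L(\log W+mu)\geq A-\mu\psi_{\nu}+m^{2}|Du|_{a}^{2}
\geq\frac{3m^{2}}{4C_{0}}-\frac{\sup|D\psi|}{f(1,\dots,1)} .
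\]
This is impossible for large $m$. Thus $\|u\|_{C^{1}}$ is bounded in terms of
$f$, $G$, $\|\underline u\|_{C^{1}}$, $\|\varphi\|_{C^{2}}$, and
$\|\psi\|_{C^{1}}$.

\emph{Existence.} Apply the continuity method to the right-hand sides
$t\psi+(1-t)f(\kappa[\underline u])(x)$, starting from $u=\underline u$ at
$t=0$. The linearized problem is solvable since $D_{n+1}\psi\geq0$. The
estimate above and Theorem \ref{T1} confine $\kappa[u]$ to a compact subset of
$\cK$. The equations are then uniformly elliptic and concave in $D^{2}u$. The
global Evans--Krylov and Schauder estimates give closedness, as in \cite{CNS5}.
So a smooth solution exists at $t=1$.

For general data let $c_{2}=\frac12\min f(\kappa[\underline u])>0$, and replace
$\psi$ with $(1-\varepsilon)\psi+\varepsilon c_{2}$. Then $\underline u$ is a
strict subsolution. It remains one after a sufficiently fine smoothing of
$\psi$, $\varphi$, and $\underline u$. The smoothing can be done preserving the
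monotonicity of $\psi$ and the equality $\underline u=\varphi$ on $\partial G$,
and with $\|\psi\|_{C^{2}}$, $\|\varphi\|_{C^{4}}$, and
$\|\underline u\|_{C^{2}}$ bounded independently of $\varepsilon$.

By Theorem \ref{T1} the corresponding solutions are bounded in $C^{2}(\bar G)$.
A subsequence converges in $C^{1}$ to some $u\in C^{1,1}(\bar G)$. Let $x_{0}$ be
a point where $u$ is twice differentiable. Its Taylor polynomial plus or minus
$t|x-x_{0}|^{2}$, shifted vertically, touches the approximating solutions from
above or below at points tending to $x_{0}$. Letting $t\downarrow0$, we find that
$\kappa[u]\in\bar\cK$ and $f(\kappa[u])\geq\psi$ at $x_{0}$, with equality if
$\kappa[u]\in\cK$. If $\kappa[u]\in\partial\cK$, equality holds because
$f=0\leq\psi$.

\emph{Uniqueness.} Let $u_{1}$ and $u_{2}$ be solutions, and let
$U=u_{1}-u_{2}$. Consider a point where $U>0$ and both functions are twice
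differentiable and satisfy the equation. Define $(a,\mu)$ there as a limit point
of the values corresponding to $\kappa[u_{2}]+(t,\dots,t)$ as $t\downarrow0$, and
let $\sigma_{j}$ be the associated vectors for $u_{2}$. Then \eqref{3.4} holds,
\eqref{3.2} holds for $u_{1}$, and
$\sum_{j}(u_{2})_{\sigma_{j}\sigma_{j}}=\mu W_{2}\psi(x,u_{2})$.

Solve \eqref{3.1} along the segment from $Du_{2}$ to $Du_{1}$. This carries the
$\sigma_{j}$ to vectors $\tilde\sigma_{j}$ that are allowed in \eqref{3.2} for
$u_{1}$. By Gronwall's inequality,
$|\tilde\sigma_{j}-\sigma_{j}|\leq C|U_{\sigma_{j}}|$. Since $D^{2}u_{1}$ is
bounded and $\psi(x,u_{1})\geq\psi(x,u_{2})$, we get
\[
\sum_{j}U_{\sigma_{j}\sigma_{j}}\geq-C_{4}|DU|_{a}-C_{4}\mu|DU| .
\]
By \eqref{3.4}, the function $\chi=e^{m|x-x^{*}|^{2}}$ with $x^{*}\notin\bar G$
and $m$ large satisfies
\[
\sum_{j}\chi_{\sigma_{j}\sigma_{j}}\geq1+C_{4}|D\chi|_{a}+C_{4}\mu|D\chi| .
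\]
If $\max U>0$, then for small $\varepsilon>0$ the function $U+\varepsilon\chi$ has
an interior maximum near which $U>0$. By Bony's maximum principle there are points
of the above kind at which $D(U+\varepsilon\chi)$ and the positive part of
$D^{2}(U+\varepsilon\chi)$ are arbitrarily small. This contradicts the last two
inequalities. So $u_{1}\leq u_{2}$, and $u_{1}=u_{2}$ by symmetry.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
We only need an admissible function equal to $\varphi$ on $\partial G$. If $G$ is
uniformly convex, add to $\varphi$ a large multiple of a uniformly convex defining
function.

Otherwise take $d_{0}$ so small that, for $d\leq d_{0}$, the level sets of $d$ are
smooth and their curvatures satisfy $(\kappa^{d},0)\in\cK$. Let
$\varphi_{0}\in C^{2}(\bar G)$ equal $\varphi$ near $\partial G$ and $|x|^{2}$ for
$d\geq d_{0}/2$. Put
$\underline u=\varphi_{0}+m[(d_{0}-d)_{+}^{3}-d_{0}^{3}]$. This function is
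admissible where $d\geq d_{0}$. Where $d<d_{0}$, with $t=3m(d_{0}-d)^{2}$,
\[
D\underline u=D\varphi_{0}-tDd,\qquad
D^{2}\underline u=D^{2}\varphi_{0}
+t\Big[-D^{2}d+\frac{2\,Dd\otimes Dd}{d_{0}-d}\Big].
\]
As $t\to\infty$, the eigenvalues of $-D^{2}d$ relative to
$I+D\underline u\otimes D\underline u$ tend uniformly to $(\kappa^{d},0)$. For
bounded $t$ the argument of Lemma \ref{L3.1} applies. Hence there is
$d_{1}\in(d_{0}/2,d_{0})$ such that the bracket is admissible for all $t\geq0$
when $d\geq d_{1}$, and then so is $\underline u$. For $d\leq d_{1}$ we have
$t\to\infty$ uniformly as $m\to\infty$, so $\underline u$ is admissible there too
if $m$ is large.
\end{proof}

\end{document}
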